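\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[mathscr]{eucal}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathscr P}
\newcommand{\cS}{\mathscr S}
\newcommand{\cB}{\mathscr B}
\newcommand{\cA}{\mathscr A}
\newcommand{\cF}{\mathscr F}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\head}[1]{\medskip\noindent{\bfseries\sffamily #1}\ }

\begin{document}

\title{Forced Lorenz attractors and robust observable chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that under every sufficiently small smooth periodic forcing, the Lorenz equations at the classical parameters have an exponentially mixing SRB measure that describes Lebesgue almost every orbit near the attractor. No forcing parameter is excluded, and the bound on the amplitude is uniform in the frequency and the waveform. For forcing with arbitrary time dependence we obtain a family of measures that attracts smooth ensembles exponentially fast. The results hold for all dissipative singular hyperbolic attractors in $\R^3$ that mix exponentially. The proof combines Tsujii's notion of virtual expansion with an entropy argument.
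\end{abstract}

\maketitle

\section{Introduction}

When a concrete differential equation is periodically forced, does it have an attractor whose chaos is seen from almost every initial condition? Wang and Ott \cite{WO} answered this question near planar homoclinic loops, for a set of forcing parameters of positive measure. We answer it for the Lorenz equations and for attractors of their type, at all small amplitudes and all frequencies.

\head{A. Forced homoclinic loops.}
In \cite{WO}, a planar equation with a homoclinic loop to a dissipative saddle is forced by $\mu(\rho h+\sin\omega t)$. For large $\omega$ and suitable $\rho$, the return maps fall under the rank one theory of Wang and Young \cite{WY1,WY2}. They have SRB measures for a set of $\mu$ with positive lower density at $0$. Some amplitudes must be excluded. The return maps fold and contract area, and parameters with sinks are interspersed with the chaotic ones \cite{OW,WOk}. Such a theorem therefore does not say what happens at a given amplitude.

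\head{B. Periodically perturbed Lorenz attractors.}
In three dimensions a saddle can contract volume and still expand area in a plane. A pair of homoclinic loops to such a saddle can unfold into a Lorenz attractor \cite{ABS,Ro}. The unforced attractor is well understood. Tucker \cite{Tu} proved that it exists at the classical parameters. It has a unique SRB measure \cite{Tu,APPV}, and this measure mixes exponentially \cite{AM1}. For statistical stability under autonomous perturbations see \cite{AS}.

Periodic forcing destroys the structure behind these results. The equilibrium becomes a saddle of the period map. Its stable and unstable manifolds can become tangent, and heterodimensional cycles can appear \cite{TS,LT}. There is no longer a one-dimensional quotient map, a uniformly expanding direction, or an invariant flow direction. Turaev and Shilnikov \cite{TS} showed that area expansion survives, so that there are no sinks. The resulting sets are called discrete Lorenz attractors, and attractors of this kind also occur in three-dimensional H\'enon maps \cite{GOST}. To our knowledge it was not known whether a periodically forced Lorenz attractor has a physical measure.

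General criteria do not settle this. The theorem of Burguet \cite{Bu2} concerns surfaces. In higher dimensions, Ben Ovadia and Burguet \cite{BB} construct generalized $u$-Gibbs measures, which need not be physical or unique. See also \cite{COSY} for SRB measures of diffeomorphisms that expand on average. The closest result is that of Tsujii and Zhang \cite{TZ}, who obtain exponential convergence to a unique physical measure near the time-one maps of generic volume-preserving Anosov flows in dimension three. Those maps have a uniformly expanding direction and no tangencies.

\head{C. A brief summary of results.}
We add a term $\mu p(t,z)$ to an equation with a dissipative, exponentially mixing, singular hyperbolic attractor. We prove that there is $\mu_0>0$ such that for all $\mu\le\mu_0$, and all $p$ in the unit ball of $C^3$ in the space variable, the forced equation forgets its initial distribution exponentially fast. Nothing is assumed about the dependence of $p$ on time. If $p$ is smooth and periodic, the period map has exactly one physical measure near the attractor. This measure is SRB, has a basin of full volume, and mixes exponentially. The same conclusions hold on an open set of diffeomorphisms.

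\smallskip
The results are stated in Section~\ref{s2}, and Section~\ref{s3} explains the mechanism in a model. Sections~\ref{s4}--\ref{s7} contain the proofs.

\head{D. Acknowledgment of earlier ideas.}
The branch sum of Section~\ref{s3}, and its use on a Sobolev space, are due to Tsujii \cite{Ts1,Ts2}; see also \cite{DD}. His theorem concerns smooth self-coverings of closed manifolds. We need a version for local maps of low regularity, and we prove one. The smoothness of the stable foliation of the unforced Lorenz attractor is due to Ara\'ujo and Melbourne \cite{AM2}. Our estimate of the branch sum starts from Misiurewicz's proof of the variational principle. Its equality case is an invariance principle in the spirit of \cite{AV,TY}. That locally constant return times obstruct exponential mixing was observed by Ruelle and Pollicott; see \cite{Po}. The perturbation argument follows Keller and Liverani \cite{KL}, and the formulation by loss of memory follows \cite{OSY}.

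\section{Statement of Results}\label{s2}

Let $G$ be a $C^\infty$ vector field on $\R^3$ with flow $\varphi_t$. A \emph{trapping region} is a bounded open set with smooth boundary across which $G$ points inward. Fix a trapping region $U$ and let
\[
\Lambda=\bigcap_{t\ge0}\varphi_t(\overline U).
\]
Only the values of $G$ near $\overline U$ matter, so we take $G$ to have compact support. We write $\|g\|_{\Lip}$ for the sum of the supremum norm and the Lipschitz constant of $g$, and $\nu(g)$ for $\int g\,d\nu$.

\medskip\noindent{\bf (H1) Singular hyperbolicity.}
The equilibria in $\Lambda$ are hyperbolic. Over $\Lambda$ there is a continuous invariant splitting $E^s\oplus E^{cu}$ into a line and a plane, and there are $K,c>0$ such that for $t\ge0$
\[
\|D\varphi_t|E^s\|\le Ke^{-ct},\qquad
\|D\varphi_t|E^s\|\,\|(D\varphi_t|E^{cu})^{-1}\|\le Ke^{-ct},
\]
\[
|\det D\varphi_t|E^{cu}|\ge K^{-1}e^{ct}.
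\]

\noindent{\bf (H2) Dissipation.}
\begin{enumerate}[\bf(a)]
\item $\operatorname{div}G<0$ on $\Lambda$.
\item At each equilibrium in $\Lambda$, the real parts $\lambda_1\ge\lambda_2>\lambda_3$ of the eigenvalues satisfy $\lambda_1-\lambda_2+\lambda_3<0$.
\end{enumerate}

\noindent{\bf (H3) Mixing.}
\begin{enumerate}[\bf(a)]
\item The flow has exactly one SRB measure $\nu$ on $\Lambda$, and Lebesgue almost every point of $U$ is generic for $\nu$.
\item There are $K,c>0$ such that for Lipschitz $g,g'$ and $t\ge0$,
\[
|\nu(g\cdot g'\circ\varphi_t)-\nu(g)\nu(g')|\le Ke^{-ct}\|g\|_{\Lip}\|g'\|_{\Lip}.
\]
\end{enumerate}
If $\Lambda$ is transitive, (H3)(a) follows from (H1) by \cite{APPV}.

The forced equation is
\begin{equation}\label{forced}
\frac{dz}{dt}=G(z)+\mu\,p(t,z).
\end{equation}
We call $p$ \emph{admissible} if it is continuous and $\|p(t,\cdot)\|_{C^3}\le1$ for all $t\in\R$. Let $\Phi_{t,t'}$ be the solution map of \eqref{forced} from time $t$ to time $t'$.

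\begin{theorem}\label{thA}
Assume {\rm(H1)--(H3)}. There are $\mu_0,K,c>0$ with the following property. For every $\mu\in[0,\mu_0]$ and every admissible $p$ there are probability measures $\nu_t$ on $U$, $t\in\R$, with $(\Phi_{t,t'})_*\nu_t=\nu_{t'}$, such that for all $t_0\le t\le t'$ and all Lipschitz $g,g'$:
\begin{enumerate}
\item For every Lipschitz probability density $\psi$ with compact support in $U$,
\[
\Big|\int (g\circ\Phi_{t_0,t})\,\psi\,dz-\nu_t(g)\Big|\le Ke^{-c(t-t_0)}\|g\|_{\Lip}\|\psi\|_{\Lip}.
\]
\item $|\nu_t(g\cdot g'\circ\Phi_{t,t'})-\nu_t(g)\nu_{t'}(g')|\le Ke^{-c(t'-t)}\|g\|_{\Lip}\|g'\|_{\Lip}$.
\item For Lebesgue almost every $z\in U$,
\[
\lim_{t\to\infty}\frac1t\int_0^t\big(g(\Phi_{0,\tau}z)-\nu_\tau(g)\big)\,d\tau=0.
\]
\item $|\nu_t(g)-\nu(g)|\le K\mu^c\|g\|_{\Lip}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thB}
In Theorem~\ref{thA}, suppose that $p$ is $C^\infty$ and periodic in $t$, with any period $T_0>0$. Then $\nu_0$ is an exponentially mixing SRB measure of the period map $\cF=\Phi_{0,T_0}$, and Lebesgue almost every point of $U$ is generic for $\nu_0$.
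\end{theorem}

Here a point is \emph{generic} for a measure if its empirical measures converge to that measure. An invariant measure is \emph{SRB} if it has a positive Lyapunov exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds. We use Ruelle's inequality, which bounds the entropy by the sum of the positive exponents. We also use the theorem of Ledrappier and Young \cite{LY}: an ergodic measure of a $C^2$ diffeomorphism with a positive exponent is SRB if and only if equality holds, and then its conditional measures are equivalent to the leaf volume.

\begin{corollary}\label{cor}
Theorems~\ref{thA} and~\ref{thB} apply to the attractor of the Lorenz equations
\[
\dot z_1=10(z_2-z_1),\qquad \dot z_2=28z_1-z_2-z_1z_3,\qquad \dot z_3=z_1z_2-\tfrac83z_3 .
\]
\end{corollary}

\begin{proof}
The attractor is transitive and singular hyperbolic, and its only equilibrium is the origin \cite{Tu,MPP}. This gives (H1) and (H3)(a). The divergence is $-41/3$. At the origin $\lambda_2=-8/3$ and $\lambda_1+\lambda_3=-11$, which gives (H2). Ara\'ujo and Melbourne \cite{AM1} proved that the SRB measure of this attractor has exponential decay of correlations for H\"older observables, which gives (H3)(b).
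\end{proof}

\begin{remark}
Fix $T_0>0$. Every $C^\infty$ diffeomorphism that is $C^3$-close to $\varphi_{T_0}$ near $\overline U$ is a period map as in Theorem~\ref{thB}. Indeed, write it on $\overline U$ as $\varphi_{T_0}\circ h$ with $h$ close to the identity. Use the isotopy $\varphi_t\circ(\mathrm{id}+\beta(t)(h-\mathrm{id}))$, where $\beta$ rises smoothly from $0$ to $1$ inside $(0,T_0)$.
\end{remark}

\begin{remark}
Hypothesis (H3)(b) cannot be dropped, since it is conclusion (2) for $\mu=0$. We neither assume nor determine the sign of the second Lyapunov exponent of $\nu_0$.
\end{remark}

\section{A model with affine branches}\label{s3}

After its stable leaves are collapsed, the time-$T$ map of a Lorenz flow becomes a many-to-one map of a surface. It expands area but does not expand the flow direction. This section shows how such a map can nevertheless smooth densities.

Fix $\sigma\in(0,1)$. For a function $u$ on $\R^2$ let
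\[
[u]^2=\iint\frac{|u(x)-u(x')|^2}{|x-x'|^{2+2\sigma}}\,dx\,dx'=c_\sigma\int|\xi|^{2\sigma}|\hat u(\xi)|^2\,d\xi .
\]
We identify $u$ with the measure $u\,dx$ and write $F_*u$ for its image under $F$. For an invertible matrix $A$ with transpose $A^*$, and $\xi\ne0$, put
\[
\vartheta(A,\xi)=\frac1{|\det A|}\Big(\frac{|\xi|}{|A^*\xi|}\Big)^{2\sigma}.
\]

\begin{lemma}\label{affine}
Let $F_j(x)=y+A_jx$ for $1\le j\le n$, and suppose that $\sum_j\vartheta(A_j,\xi)\le\Theta$ for all $\xi\neq0$. Then
\[
\Big[\sum_j(F_j)_*v_j\Big]^2\le\Theta\sum_j[v_j]^2 .
\]
\end{lemma}

\begin{proof}
The Fourier transform of $(F_j)_*v_j$ is $e^{-iy\cdot\xi}\hat v_j(A_j^*\xi)$. By the Cauchy--Schwarz inequality,
\[
|\xi|^{2\sigma}\Big|\sum_j\hat v_j(A_j^*\xi)\Big|^2\le\Theta\sum_j|\det A_j|\,|A_j^*\xi|^{2\sigma}|\hat v_j(A_j^*\xi)|^2 .
\]
Integrate, and change variables in each term.
\end{proof}

For example, let $A_j=\left(\begin{smallmatrix}n&0\\ c_j&1\end{smallmatrix}\right)$. The second coordinate is the flow direction, and $c_j$ is the slope of the return time on the $j$th branch. If all $c_j$ vanish, the sum equals $1$ at $\xi=(0,1)$ and nothing is gained. If $c_j=j$ and $\sigma<1/2$, each $\xi$ is expanded by most of the $A_j^*$, and one can take $\Theta=O(n^{-2\sigma})$. Thus smoothing comes from the dependence of the unstable direction on the past. A bound on $\Theta$ involves only finitely many derivative matrices at a time, so it persists under perturbations that create tangencies.

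The proof of Theorem~\ref{thA} has three steps. We collapse the stable leaves of the forced equation (Section~\ref{s4}). We show that the branch sum of the unforced equation is small (Section~\ref{s5}). We then deduce exponential contraction for arbitrary products of the forced transfer operators (Section~\ref{s6}).

\section{Standard forms around the attractor}\label{s4}

\noindent{\bf Notation.} The letters $K$ and $c$ denote positive constants that may change from line to line. They are independent of time, of $p$ and of $\mu$. We write $\|u\|_1$ for the $L^1$ norm or the total variation.

\subsection{Stable foliations}
Let $\lambda_1\ge\lambda_2>\lambda_3$ be the Lyapunov exponents of an ergodic measure on $\Lambda$. By (H1), $\lambda_3$ is negative and belongs to $E^s$, and $\lambda_1+\lambda_2>0$. The vector $G(z)$ has a bounded backward orbit, so it lies in $E^{cu}$. If the measure is not concentrated at an equilibrium, then $G$ has exponent zero by recurrence. In that case $\lambda_1>\lambda_2=0$, and we write $E^u$ for the Oseledets line of $\lambda_1$. Hence (H2) gives
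\begin{equation}\label{bunch}
\lambda_1-\lambda_2+\lambda_3<0\quad\text{for every ergodic measure on }\Lambda .
\end{equation}

\begin{proposition}\label{fol}
After a constant rescaling of time, there are $\gamma\in(0,1)$ and trapping regions $\Lambda\subset U_0\Subset U_1\Subset U_2\subset U$ such that for small $\mu$ there are line fields $E^s_t$ on $U_2$ with the following properties.
\begin{enumerate}[(a)]
\item $D\Phi_{t,t'}E^s_t=E^s_{t'}$ for $t\le t'$. The map $D\Phi_{t,t+1}$ contracts $E^s_t$ by a factor of at most $1/2$, and expands area on $N_t=\R^3/E^s_t$ by a factor of at least $2$.
\item The $E^s_t$ are uniformly bounded in $C^{1+\gamma}$. As $\mu\to0$ they converge in $C^1$, uniformly in $t$ and $p$, to the line field for $\mu=0$, which extends $E^s$.
\item If $p$ is periodic in $t$, then $E^s_t$ has the same period.
\end{enumerate}
\end{proposition}

Proposition~\ref{fol} is proved in Section~\ref{s7.1}. The integral curves of $E^s_t$ are the \emph{leaves} at time $t$. They form a $C^{1+\gamma}$ foliation. Its holonomy along a leaf arc identifies the planes $N_t$ at the two ends, and these identifications commute with $D\Phi_{t,t'}$. From now on $f=\varphi_1$.

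\subsection{Sections and transfer operators}
Choose $r>0$ so that for $z\in\overline U_0$ and small $\mu$, the ball $B(z,10r)$ lies in $U_1$, and on this ball every $E^s_t$ makes an angle less than $1/100$ with $E^s(z)$. Cover $\overline U_0$ by balls $B(z_i,r)$ with $z_i\in\overline U_0$, $1\le i\le k$. Take smooth functions $0\le\chi_i\le1$, supported in these balls, with $\sum\chi_i=1$ on $\overline U_0$.

Let $\Sigma_i$ be the flat open disc of radius $4r$ centered at $z_i$ and orthogonal to $E^s(z_i)$. Let $D_i$ be the concentric closed disc of radius $2r$. Projection along the leaves at time $t$ gives a $C^{1+\gamma}$ map $\pi_{i,t}:B(z_i,3r)\to\Sigma_i$, which sends $B(z_i,r)$ into $D_i$. We draw $\Sigma=\bigsqcup\Sigma_i$ as a disjoint union of discs in $\R^2$ and put $D=\bigcup D_i$. Points and measures on $\Sigma$ are also regarded as points and measures in $\R^3$.

For a measure $m$ on $\overline U_0$ define
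\[
\cS_tm=\sum_i(\pi_{i,t})_*(\chi_im).
\]
Let $T$ be a large integer, to be fixed in Section~\ref{s6}. For small $\mu$ we have $\Phi_{t,t+T}(\overline U)\subset U_0$. For $u\in L^1(D)$ define
\begin{equation}\label{P}
\cP_tu=\cS_{t+T}(\Phi_{t,t+T})_*u=\sum_i(F_i)_*(w_iu),
\end{equation}
where $F_i=\pi_{i,t+T}\circ\Phi_{t,t+T}$ and $w_i=\chi_i\circ\Phi_{t,t+T}$. Since $\Sigma$ is transverse to the leaves, so is its image. Hence $F_i$ is a $C^{1+\gamma}$ local diffeomorphism on the open subset of $\Sigma$ where it is defined. The operator $\cP_t$ is positive and preserves integrals. Put
\[
\cP^{(n)}_t=\cP_{t+(n-1)T}\cdots\cP_{t+T}\cP_t .
\]

We say that $m'$ is a \emph{slide of $m$ of length $\ell$} if $m'=\int\kappa_z\,dm(z)$, where $\kappa_z$ is a probability measure on the points joined to $z$ by a leaf arc in $\overline U_1$ of length at most $\ell$. Each $\cS_t$ produces a slide of length $2r$, and each unit of time halves the length of a slide. Summing a geometric series, we obtain the following.

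\begin{lemma}\label{slide}
The measure $\cP^{(n)}_tu$ is a slide of $(\Phi_{t,t+nT})_*u$ of length $4r$, and $\cP^{(n)}_t\cS_tm$ is a slide of $(\Phi_{t,t+nT})_*m$ of length $4r$. If $m'$ is a slide of $m$ of length $4r$ at time $t$, then for $t'\ge t$
\[
\Big|\int g\circ\Phi_{t,t'}\,d(m-m')\Big|\le K2^{-(t'-t)}\|g\|_{\Lip}\|m\|_1 .
\]
\end{lemma}

\section{Estimates on backward branches}\label{s5}

In this section $\mu=0$, and we drop the subscript $t$. Fix $\sigma\in(0,\gamma)$ so small that
\begin{equation}\label{sigma}
\lambda_1+(1+2\sigma)\lambda_2>0\quad\text{at every equilibrium in }\Lambda .
\end{equation}
With $F_i=\pi_i\circ f^T$, define
\begin{gather*}
Y_i=\{x\in\Sigma:\ \dist(x,D)\le r,\ f^T(x)\in\overline B(z_i,2r)\},\\
\Theta_T=\sup_{i,\,y,\,\xi}\ \sum_{x\in Y_i,\ F_i(x)=y}\vartheta(DF_i(x),\xi).
\end{gather*}
Each sum is finite because $Y_i$ is compact.

\begin{proposition}\label{key}
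$\liminf_{T\to\infty}\Theta_T=0$.
\end{proposition}

We call $E^u$ \emph{holonomy invariant} if there is a set $Z$ of full $\nu$-measure such that, whenever $z,z'\in Z$ are joined by a leaf arc, the holonomy carries the image of $E^u(z)$ in $N(z)$ to the image of $E^u(z')$ in $N(z')$. Proposition~\ref{key} follows from the next two lemmas.

\subsection{Large branch sums force holonomy invariance}

\begin{lemma}\label{inv}
If $\liminf\Theta_T>0$, then $E^u$ is holonomy invariant.
\end{lemma}

\begin{proof}
{\sffamily Step 1. An invariant measure.}
Let $X$ be the compact space of pairs $(z,[\eta])$, where $z\in\overline U_1$ and $\eta$ is a nonzero covector annihilating $E^s(z)$, taken up to scale. Define
\begin{gather*}
\hat f(z,[\eta])=(fz,[\eta\circ Df(z)^{-1}]),\\
a(z)=\ln|\det Df|N(z)|,\qquad b(z,[\eta])=\ln\frac{|\eta|}{|\eta\circ Df(z)^{-1}|}.
\end{gather*}
For each large $T$ choose $(i,y,\xi)$ for which the sum defining $\Theta_T$ is at least $c$. Lift each point $x$ of this sum to
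\[
\hat x=(x,[\xi\circ D\pi_i\circ Df^T(x)])\in X .
\]
Up to factors bounded independently of $T$, the term $\vartheta(DF_i(x),\xi)$ equals
\[
\exp\Big(-\sum_{j<T}(a+2\sigma b)(\hat f^j\hat x)\Big).
\]
Let $m_T$ be the probability measure on the points $\hat x$ proportional to these exponentials, and put $\bar m_T=\frac1T\sum_{j<T}\hat f^j_*m_T$. The normalizing constant is bounded below, so the Shannon entropy of $m_T$ satisfies
\begin{equation}\label{shannon}
H(m_T)\ge T\int(a+2\sigma b)\,d\bar m_T-K .
\end{equation}
Along a subsequence, $\bar m_T$ converges to an $\hat f$-invariant measure $\hat m$. Its projection $m$ is carried by $\Lambda$.

\smallskip\noindent{\sffamily Step 2. An entropy bound.}
Let $Q$ be the partition of $\overline U_1$ by a grid of cubes of small side $\delta$. By Fubini's theorem we can translate the grid so that
\begin{equation}\label{bdry}
\sum_jm\{z:\dist(z,\partial Q)<2^{-j/2}\}<\infty .
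\end{equation}
On each cube, project along the leaves to a fixed transverse plane. Let $q(z)$ be the projection of $z$, and let $\Xi(z,[\eta])\in\R P^1$ be the class of the covector on that plane which pulls back to $\eta$. Two points of a cube have the same $q$ exactly when they are joined by a leaf arc of length at most $4\delta$. They then have the same $\Xi$ exactly when their covectors correspond under holonomy.

For $\delta$ small, the preimage under $f$ of such an arc is a short, nearly straight leaf arc. Therefore:
\begin{itemize}
\item[($*$)] If $z,z'$ lie in one cube, and $fz,fz'$ lie in one cube and have the same $q$, then $z,z'$ have the same $q$. The same statement holds for $(q,\Xi)$ and $\hat f$.
\end{itemize}
Let $\cA$ and $\hat\cA$ be the $\sigma$-algebras generated by $(Q,q)$ and by $(Q,q,\Xi)$. For a partition or $\sigma$-algebra $R$, write $R_j=\hat f^{-j}R$ and $R^{[j,l]}=R_j\vee\dots\vee R_l$.

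The points $f^Tx$ lie on one nearly straight leaf arc, and their covectors correspond under holonomy. By ($*$), two points $\hat x$ that visit the same cubes at times $j,\dots,T$ have the same $(q,\Xi)$ at these times. In particular, an atom of $Q^{[0,T]}$ contains at most one point $\hat x$ from each of the $k$ discs of $\Sigma$.

Let $R\subset\hat\cA$ be a finite partition with $\hat m$-null boundary, and let $n\ge1$. For $j\le T-n$, the partition $R^{[j+1,j+n]}$ is determined by $Q^{[j+1,T]}$ on the support of $m_T$. Since conditional entropy is concave in the measure,
\begin{align*}
H(m_T)&\le\ln k+\sum_{j=0}^TH_{m_T}\big(Q_j\mid Q^{[j+1,T]}\big)\\
&\le\ln k+n\ln\#Q+T\,H_{\bar m_T}\big(Q\mid R^{[1,n]}\big).
\end{align*}
Combine this with \eqref{shannon} and let $T\to\infty$. Then let $n\to\infty$ and let $R$ increase to $\hat\cA$. We obtain
\begin{equation}\label{chain}
\int(a+2\sigma b)\,d\hat m\le H_{\hat m}\big(Q\mid\hat\cA^{[1,\infty)}\big)\le H_m\big(Q\mid Q^{[1,\infty)}\big)\le h_m(f).
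\end{equation}

\smallskip\noindent{\sffamily Step 3. Identification of the measure.}
Consider an ergodic component of $\hat m$. The integral of $a$ is $\lambda_1+\lambda_2$, and the integral of $b$ is $\lambda_1$ or $\lambda_2$.

If the component lies over an equilibrium, then its projection has entropy zero, while $a+2\sigma b$ has positive integral by \eqref{sigma}. Otherwise $\lambda_2=0$, and by Oseledets' theorem there are two cases. Either $\eta$ annihilates $G$ and $b$ has integral $\lambda_1>0$, or $\eta$ annihilates $E^u$ and $b$ has integral $0$. In both cases the entropy of the projection is at most $\lambda_1$.

Thus on every component the integral of $a+2\sigma b$ is at least the entropy of the projection. By \eqref{chain}, equality holds on almost every component. For such a component, $\eta$ annihilates $E^u$ and the projection is an SRB measure of $f$. The average of this projection along the flow is $\nu$ by (H3)(a). Since $\nu$ is ergodic for $f$ by (H3)(b), the projection is $\nu$ itself.

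So $m=\nu$, the measure $\hat m$ lives on the graph of the annihilator of $E^s\oplus E^u$, and all terms of \eqref{chain} equal $h=h_\nu(f)$.

\smallskip\noindent{\sffamily Step 4. The case of equality.}
By the chain rule and invariance,
\[
H\big(Q^{[-n,0]}\mid\hat\cA^{[1,\infty)}\big)\ge\sum_{j=0}^nH\big(Q_{-j}\mid\hat\cA^{[-j+1,\infty)}\big)=(n+1)h .
\]
On the other hand,
\[
H\big(Q^{[-n,0]}\mid\cA^{[1,\infty)}\big)\le H\big(Q^{[-n,0]}\mid Q^{[1,\infty)}\big)=(n+1)h .
\]
Since $\cA\subset\hat\cA$, the two left sides are equal. Hence $Q^{(-\infty,0]}$ and $\hat\cA^{[1,\infty)}$ are conditionally independent given $\cA^{[1,\infty)}$.

The $\sigma$-algebras $Q^{(-\infty,0]}$ and $\cA^{[1,\infty)}$ together separate the points of $\Lambda$. Indeed, two points that they do not separate are joined by leaf arcs of length at most $4\delta$ at all negative times, by ($*$), and so they coincide. Now $\Xi\circ\hat f$ is almost everywhere a function of the base point, and it is $\hat\cA^{[1,\infty)}$-measurable. Conditional independence therefore makes it $\cA^{[1,\infty)}$-measurable modulo null sets.

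It follows that there is an $f$-invariant set $Z$ of full measure on which $\Xi$ is determined by the values of $(Q,q)$ along the forward orbit. By \eqref{bdry} and the Borel--Cantelli lemma, we may assume that each $z\in Z$ satisfies $\dist(f^jz,\partial Q)\ge2^{-j/2}$ for large $j$. If $z,z'\in Z$ are joined by a leaf arc, the $j$th image of that arc has length $O(2^{-j})$. So the two orbits eventually have the same $(Q,q)$, and hence the same $\Xi$. Since holonomy commutes with $Df$, it carries $E^u(z)$ to $E^u(z')$ modulo $E^s$.
\end{proof}

\subsection{Holonomy invariance contradicts mixing}

\begin{lemma}\label{noninv}
$E^u$ is not holonomy invariant.
\end{lemma}

\begin{proof}
Suppose that it is, with full measure set $Z$.

\smallskip\noindent{\sffamily Step 1. A section with locally constant return times.}
The conditional measures of $\nu$ are equivalent to arc length. By Fubini's theorem there are $z_0\in\operatorname{supp}\nu$ and a short open arc $I\ni z_0$ of its unstable curve with the following property. For almost every $(v,t)\in I\times\R$, the point $\varphi_tv$ lies in $Z$ and $E^u(\varphi_tv)$ is tangent to $\varphi_tI$.

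Let $W$ be the union of the arcs $\varphi_\tau I$ for small $|\tau|$. This surface is transverse to the leaves. Let $S$ be the union of short open leaf arcs centered on $I$. It is a $C^1$ disc transverse to $G$. We take it so small that visits of an orbit to $S$ are at least $t_1>0$ apart in time.

We claim that if $z\in S$ and $\varphi_tz\in S$ with $t>0$, then $\varphi_t$ maps a neighborhood of $z$ in $S$ into $S$. Let $v,v'\in I$ be the centers of the arcs through $z$ and $\varphi_tz$. Then $\varphi_tv$ and $v'$ are joined by a leaf arc. The holonomy along it is a local $C^1$ diffeomorphism from $\varphi_tW$ to $W$, so it preserves null sets. It therefore maps tangents of the curves $\varphi_{t+\tau}I$ to tangents of the curves $\varphi_{\tau}I$ almost everywhere, and by continuity everywhere. So it maps a neighborhood of $\varphi_tv$ in $\varphi_tI$ into $I$. Since $\varphi_t$ preserves leaves, the claim follows.

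\smallskip\noindent{\sffamily Step 2. Counting return times.}
Let $S'\subset S$ be a compact disc containing $z_0$ in its interior. Let $\mathscr T$ be the set of $t>0$ such that $\varphi_tS'$ meets $S'$. Suppose that $z$ and $\varphi_tz$ lie in $S'$. By the claim and connectedness, $\varphi_t$ maps the whole disc of radius $ce^{-Kt}$ about $z$ in $S$ into $S$. Covering $S'$ by such discs, we get
\[
\#(\mathscr T\cap[0,t])\le Ke^{Kt}.
\]
Since also $\mathscr T\subset[t_1,\infty)$, there is $K_1$ with $\sum_{\tau\in\mathscr T}e^{-K_1\tau}\le1/2$. Consequently there are at most $2e^{K_1t}$ finite sequences in $\mathscr T$ with sum at most $t$.

The measure $\nu$ induces a probability measure $\nu'$ on $S'$ that is invariant under the first return map. The return time $\tau$ is integrable. Let $\tau_n\ge nt_1$ be the time of the $n$th return. Given $\varepsilon>0$, choose $t_*$ with $\int_{\tau>t_*}\tau\,d\nu'<\varepsilon/2$.

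With probability at least $1/2$, those of the first $n$ returns that take longer than $t_*$ have total duration at most $\varepsilon n$. On this event their total takes at most $2e^{K_1\varepsilon n}$ values. The total of the other returns takes at most $(n+1)^{\#(\mathscr T\cap[0,t_*])}$ values. So for every large $n$ there is $t\ge nt_1$ with
\[
\nu'(\tau_n=t)\ge e^{-2K_1\varepsilon n}.
\]

\smallskip\noindent{\sffamily Step 3. A slowly decaying correlation.}
For small $\rho$ take a function $g\ge0$ that equals $1$ on $\bigcup_{0\le\tau\le\rho}\varphi_\tau S'$, vanishes outside the $K\rho$-neighborhood of $S'$, and has $\|g\|_{\Lip}\le K/\rho$. Then $\nu(g)\le K\rho$ by invariance. By Step 2 and (H3)(b),
\[
c\rho\,e^{-2K_1\varepsilon n}\le\nu(g\cdot g\circ\varphi_t)\le K\rho^2+K\rho^{-2}e^{-ct_1n}.
\]
With $\rho=e^{-3K_1\varepsilon n}$, this fails for $\varepsilon$ small and $n$ large.
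\end{proof}

\section{Proof of Theorems~\ref{thA} and~\ref{thB}}\label{s6}

\subsection{The transfer operators}
Let $\cB$ be the space of complex functions on $\R^2$, supported in $D$, for which
\[
\|u\|=[u]+\|u\|_1<\infty .
\]
Its unit ball is compact in $L^1$. Let $\cB_0$ be the subspace of functions with integral zero.

\begin{proposition}\label{LY}
There are arbitrarily large $T$ such that, for $\mu$ small and all $t$,
\[
\|\cP_tu\|\le\tfrac12\|u\|+K\|u\|_1\qquad(u\in\cB).
\]
Here $K$ and the bound on $\mu$ depend on $T$.
\end{proposition}

Proposition~\ref{LY} is deduced from Proposition~\ref{key} in Section~\ref{s7.2}. Fix such a $T$, so large that
\begin{equation}\label{Tlarge}
4r\,2^{-T}\sum_i\|\chi_i\|_{\Lip}<1 .
\end{equation}
From now on constants may depend on $T$. Since $\|\cP_tu\|_1\le\|u\|_1$, iteration gives
\begin{equation}\label{LYn}
\|\cP^{(n)}_tu\|\le2^{-n}\|u\|+K\|u\|_1 .
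\end{equation}
Write $\cP$ and $\cS$ for the operators with $\mu=0$.

\begin{lemma}\label{gap}
The spectral radius of $\cP$ on $\cB_0$ is less than $1$.
\end{lemma}

\begin{proof}
By \eqref{LYn} and Hennion's theorem \cite{He}, the essential spectral radius is at most $1/2$ and the spectral radius is at most $1$. It remains to show that $u\in\cB_0$ and $\cP u=e^{i\theta}u$ imply $u=0$.

We have $\cP|u|\ge|u|$, and the integrals agree, so $\cP|u|=|u|$. By Lemma~\ref{slide}, the sequences $e^{-ij\theta}f^{jT}_*u$ and $f^{jT}_*|u|$ are Cauchy when tested against Lipschitz functions. Their weak limits $m$ and $m^+$ satisfy
\[
f^T_*m=e^{i\theta}m,\qquad f^T_*m^+=m^+,\qquad|m|\le m^+ .
\]
The set of $\nu$-generic points is a union of leaves and has full volume in $U_2$, so it has full area in $\Sigma$. Hence
\[
\frac1T\int_0^T(\varphi_t)_*m^+\,dt=\|u\|_1\,\nu .
\]
As $\nu$ is ergodic for $f^T$, this forces $m^+=\|u\|_1\nu$. So $m$ has a bounded density with respect to $\nu$, and the density is an eigenfunction of $f^T$. By mixing it is constant. The constant is $\int u=0$. Thus $f^{jT}_*u\to0$ weakly.

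Let $g$ be continuous on $\Sigma$ with $|g|\le1$, and put $\tilde g=\sum_i\chi_i\cdot g\circ\pi_i$. This function is continuous. Along leaves its Lipschitz constant is at most $\sum\|\chi_i\|_{\Lip}$. The measure $f^T_*\cP^{j-1}u$ is a slide of $f^{jT}_*u$ of length $4r2^{-T}$. Therefore
\begin{align*}
\Big|\int gu\Big|&=\Big|\int\tilde g\,d(f^T_*\cP^{j-1}u)\Big|\\
&\le\Big|\int\tilde g\,d(f^{jT}_*u)\Big|+4r\,2^{-T}\sum_i\|\chi_i\|_{\Lip}\,\|u\|_1 .
\end{align*}
Let $j\to\infty$ and take the supremum over $g$. By \eqref{Tlarge}, $u=0$.
\end{proof}

\begin{proposition}\label{contr}
For $\mu$ small, $\|\cP^{(n)}_tu\|\le Ke^{-cn}\|u\|$ for all $u\in\cB_0$, $t$ and $n$.
\end{proposition}

\begin{proof}
As $\mu\to0$, the maps $F_i$ and weights $w_i$ in \eqref{P} converge in $C^1$ to those for $\mu=0$, uniformly in $t$ and $p$. So $\cP_tu\to\cP u$ in $L^1$ for continuous $u$. The operators are contractions of $L^1$, and the unit ball of $\cB$ is compact in $L^1$. Hence
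\[
\|(\cP_t-\cP)u\|_1\le\varepsilon(\mu)\|u\|,\qquad\varepsilon(\mu)\to0 .
\]
Telescoping, and using \eqref{LYn} and Lemma~\ref{gap}, we get for $u\in\cB_0$
\[
\|\cP^{(n)}_tu\|_1\le K\big(e^{-cn}+n\varepsilon(\mu)\big)\|u\| .
\]
Applying \eqref{LYn} to $n$ further steps gives
\[
\|\cP^{(2n)}_tu\|\le K\big(2^{-n}+e^{-cn}+n\varepsilon(\mu)\big)\|u\| .
\]
Choose $n$, and then $\mu_0$, so that the factor on the right is at most $1/2$, and iterate.
\end{proof}

\subsection{Proof of Theorem~\ref{thA}}

\noindent{\bf Loss of memory.}
Let $u\in\cB_0$ and $t\ge t_0$, and put $n=\lfloor(t-t_0)/2T\rfloor$. By Lemma~\ref{slide} we may replace $(\Phi_{t_0,t_0+nT})_*u$ by $\cP^{(n)}_{t_0}u$ at an exponentially small cost. Proposition~\ref{contr} then gives
\begin{equation}\label{mem0}
\Big|\int(g\circ\Phi_{t_0,t})\,u\Big|\le Ke^{-c(t-t_0)}\|g\|_{\Lip}\|u\| .
\end{equation}

Let $\psi$ be Lipschitz with compact support in $U$, and put
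\[
u_\psi=\cS_{t_0+T}(\Phi_{t_0,t_0+T})_*\psi .
\]
Integrating along leaves in the $C^{1+\gamma}$ charts shows that $u_\psi$ is $\gamma$-H\"older. Since $\sigma<\gamma$, we have $\|u_\psi\|\le K\|\psi\|_{\Lip}$. By Lemma~\ref{slide}, the estimate \eqref{mem0} therefore holds with $\psi$ and $\|\psi\|_{\Lip}$ in place of $u$ and $\|u\|$, provided that $\int\psi=0$.

Fix a smooth probability density $\psi_0$ with compact support in $U_0$. Apply the last estimate to $(\Phi_{t_0-\tau,t_0})_*\psi_0-\psi_0$ for $0\le\tau\le1$. It shows that the weak limit
\begin{equation}\label{nut}
\nu_t=\lim_{t_0\to-\infty}(\Phi_{t_0,t})_*\psi_0
\end{equation}
exists and is approached exponentially fast. Clearly $(\Phi_{t,t'})_*\nu_t=\nu_{t'}$. Subtract a multiple of $\psi_0$ from $\psi$, or a multiple of $\cS_{t_0}\psi_0$ from $u$. We obtain, for all $\psi$ as above and all $u\in\cB$,
\begin{equation}\label{mem}
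\begin{aligned}
\Big|\int\big(g\circ\Phi_{t_0,t}-\nu_t(g)\big)\psi\Big|&\le Ke^{-c(t-t_0)}\|g\|_{\Lip}\|\psi\|_{\Lip},\\
\Big|\int\big(g\circ\Phi_{t_0,t}-\nu_t(g)\big)u\Big|&\le Ke^{-c(t-t_0)}\|g\|_{\Lip}\|u\| .
\end{aligned}
\end{equation}
This proves (1).

\medskip\noindent{\bf Correlations.}
We claim that for $t_0\le t\le t'$,
\begin{multline}\label{three}
\Big|\int(g\circ\Phi_{t_0,t})\big(g'\circ\Phi_{t_0,t'}-\nu_{t'}(g')\big)\psi\Big|\\
\le Ke^{-c(t'-t)}\|g\|_{\Lip}\|g'\|_{\Lip}\|\psi\|_{\Lip}.
\end{multline}
Normalize the three norms to be $1$. Put $\Delta=t'-t$ and let $\varepsilon>0$ be a small constant.

If $t-t_0\le\varepsilon\Delta+T$, then $(g\circ\Phi_{t_0,t})\psi$ has Lipschitz norm at most $Ke^{K\varepsilon\Delta}$, and the claim follows from \eqref{mem}.

Otherwise choose $t_1=t_0+nT$, with $n\ge1$, such that $\varepsilon\Delta\le t-t_1\le\varepsilon\Delta+T$. The function $u=\cP^{(n-1)}_{t_0+T}u_\psi$ is a slide of $(\Phi_{t_0,t_1})_*\psi$, and $\|u\|\le K$ by \eqref{LYn}. Along the leaves at time $t_1$, the integrand
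\[
(g\circ\Phi_{t_1,t})\big(g'\circ\Phi_{t_1,t'}-\nu_{t'}(g')\big)
\]
has Lipschitz constant at most $K2^{-\varepsilon\Delta}$. So we may integrate it against $u$ instead, at a cost of this order. Since $\|(g\circ\Phi_{t_1,t})u\|\le Ke^{K\varepsilon\Delta}$, the claim again follows from \eqref{mem}.

Taking $\psi=\psi_0$ and $t_0\to-\infty$ in \eqref{three} proves (2).

\medskip\noindent{\bf Time averages.}
By \eqref{three}, the average in (3) has second moment $O(1/t)$ with respect to each probability density $\psi$. By the Borel--Cantelli lemma it tends to zero almost everywhere along $t=n^2$. The integrand is bounded, so it tends to zero along all $t$. Countably many $\psi$ and $g$ suffice. This proves (3).

\medskip\noindent{\bf Dependence on the forcing.}
For $\mu=0$, the measure \eqref{nut} does not depend on $t$, and it equals $\nu$ by (3) and (H3)(a). Gronwall's inequality gives $|\Phi_{t-\tau,t}-\varphi_\tau|\le K\mu e^{K\tau}$. By (1), applied to both equations,
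\[
|\nu_t(g)-\nu(g)|\le K\big(e^{-c\tau}+\mu e^{K\tau}\big)\|g\|_{\Lip}.
\]
Taking $\tau$ to be a small multiple of $\ln\mu^{-1}$ proves (4).\qed

\subsection{Proof of Theorem~\ref{thB}}
By \eqref{nut}, $\nu_{t+T_0}=\nu_t$. So $\nu_0$ is $\cF$-invariant, and it mixes exponentially by Theorem~\ref{thA}(2). The argument for (3), at the times $nT_0$, shows that almost every point of $U$ is generic for $\nu_0$. It remains to prove the SRB property.

Let $\lambda_1\ge\lambda_2$ be the exponents of $\nu_0$ on $N_0$. By Proposition~\ref{fol}, $\lambda_1+\lambda_2>0$ and the third exponent is negative. So the positive exponents have sum
\[
\chi=\max(\lambda_1,\lambda_1+\lambda_2)>0 .
\]

The densities $\cP^{(n)}_{-nT}\cS_{-nT}\psi_0$ are bounded in $\cB$, so a subsequence converges in $L^1$ to a probability density $u$. They are slides of length $4r$ of the measures $(\Phi_{-nT,0})_*\psi_0$, which converge to $\nu_0$. The pairs of points joined by a leaf arc in $\overline U_1$ of length at most $4r$ form a compact set. Passing to the limit, we get a coupling of $\nu_0$ and $u$ carried by this set.

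Take a $\sigma$-compact set of Oseledets regular points with full $\nu_0$-measure. The coupling shows that the leaves through it cover a set of positive area in $\Sigma$, and hence a set of positive volume. At two points of a leaf, the maps induced by $D\cF^n$ on $N_0$ differ by uniformly bounded holonomies. So on a set of positive volume,
\[
\max_{j=1,2}\ \limsup_{n\to\infty}\frac1n\ln\|\wedge^jD\cF^n(z)\|\ge\chi .
\]

Burguet \cite{Bu1} proved the following for every $C^\infty$ map of a compact manifold. For Lebesgue almost every $z$, some limit of the empirical measures of $z$ has entropy at least the upper exponential growth rate at $z$ of the exterior powers of the derivative. We apply this after cutting off $p$ away from $\overline U$ and placing the equation on a large torus. Almost every point of $U$ is generic for $\nu_0$, so $h_{\nu_0}(\cF)\ge\chi$. By Ruelle's inequality and \cite{LY}, $\nu_0$ is an SRB measure.\qed

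\section{Computational proofs}\label{s7}

\subsection{Proof of Proposition~\ref{fol}}\label{s7.1}
This is the proof of the $C^r$ section theorem \cite{HPS}, applied to a sequence of maps. On $\Lambda$ let $N=\R^3/E^s$ and
\[
\kappa_t=\|D\varphi_t|E^s\|\,\|(D\varphi_t|N)^{-1}\| .
\]
The functions $\ln(\kappa_t\|D\varphi_t\|)$ are continuous and subadditive. By \eqref{bunch}, their growth rate is negative for every ergodic measure. By the semi-uniform subadditive ergodic theorem \cite{SS}, their maxima on $\Lambda$ tend to $-\infty$. We can therefore rescale time, and then choose $\gamma>0$, so that on $\Lambda$
\[
\kappa_1\|Df\|^{1+\gamma}<\tfrac14,\qquad\|Df|E^s\|<\tfrac14,\qquad|\det Df|N|>4 .
\]

For $F=\Phi_{t,t+1}$ and a line $\ell\in\R P^2$, let $\Gamma(z,\ell)=DF(z)^{-1}\ell$. When $\mu=0$ and $z\in\Lambda$, the norm of $\partial_\ell\Gamma$ at $\ell=E^s(fz)$ is $\kappa_1(z)$. Extend $E^s$ continuously to a neighborhood of $\Lambda$, and let $C(z)\subset\R P^2$ be the closed disc of radius $\alpha$ about it. Arbitrarily small trapping regions exist, as sublevel sets of a smooth Lyapunov function. Choose $\alpha$, then $U_2$, then $\mu$ small. By continuity, for $z\in\overline U_2$:
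\begin{itemize}
\item $\|\partial_\ell\Gamma\|\max(1,\|DF(z)\|)^{1+\gamma}\le1/3$ on $C(Fz)$;
\item $\Gamma(z,\cdot)$ maps $C(Fz)$ into the disc of radius $3\alpha/4$ concentric with $C(z)$;
\item the contraction and area bounds in (a) hold for every line in $C(z)$.
\end{itemize}

\noindent{\bf $C^0$ estimates.}
On line fields $e$ with $e(z)\in C(z)$, the transform $e\mapsto e'=\Gamma(\cdot,e\circ F)$ contracts the uniform distance by $1/3$. Start from a fixed smooth field at time $t+n$, pull it back to time $t$, and let $n\to\infty$. The limits $E^s_t$ form the unique family in these discs that is invariant under the maps $\Phi_{t,t+1}$. Uniqueness gives (c). It also gives invariance under $\Phi_{t,t+\tau}$ for small $\tau$, because pulling back by these maps produces another such family. Composition gives invariance for all $\tau\ge0$. Since $F$ is within $O(\mu)$ of $f$ in $C^1$, the field $E^s_t$ is within $O(\mu)$ of the field for $\mu=0$.

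\smallskip\noindent{\bf $C^{1+\gamma}$ estimates.}
We have
\[
De'=\partial_z\Gamma+\partial_\ell\Gamma\cdot(De\circ F)\cdot DF ,
\]
and $\Gamma$ is uniformly bounded in $C^2$. Let $|\cdot|_\gamma$ denote the H\"older constant over pairs of points at a small fixed maximal distance, measured by parallel transport in $\R P^2$. Then
\[
\|De'\|\le K+\tfrac13\|De\|,\qquad|De'|_\gamma\le K(1+\|De\|)^2+\tfrac12|De|_\gamma .
\]
In the second inequality the last term comes from the variation of $De\circ F$. The first term absorbs all other variations, as well as the pairs whose images are too far apart. So the iterates are uniformly bounded in $C^{1+\gamma}$, and so are their limits. Interpolation with the $C^0$ estimate gives convergence in $C^1$.\qed

\subsection{Proof of Proposition~\ref{LY}}\label{s7.2}
We write $K_0$ for constants that depend only on $\sigma$, and we use three elementary inequalities.
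\begin{enumerate}[(i)]
\item If each point lies in the support of at most $M$ of the functions $v_j$, then
\[
\Big[\sum_j v_j\Big]^2\le2M\sum_j[v_j]^2 .
\]
Indeed, at most $2M$ of the differences $v_j(x)-v_j(x')$ are nonzero.
\item If finitely many $\gamma$-H\"older functions satisfy $\sum\beta_j^2\le1$, then
\[
\sum_j[\beta_jv]^2\le2[v]^2+K\|v\|_{L^2}^2 ,
\]
where $K$ depends on their number and their H\"older norms. To see this, write the difference of $\beta_jv$ as $\beta_j(x)(v(x)-v(x'))+v(x')(\beta_j(x)-\beta_j(x'))$ and use $\sigma<\gamma$.
\item Let $h$ be $C^{1+\gamma}$ on a disc $B$ of radius $\rho$, with $\|Dh-I\|\le1/2$. If $v$ is supported in the concentric disc of radius $3\rho/4$, then
\[
[h_*v]^2\le K_0[v]^2+K\|v\|_{L^2}^2 ,
\]
where $K$ depends on $\rho$ and the norm of $h$. Indeed, division by $\det Dh$ is handled by (ii). Pairs of points in $h(B)$ are handled by a bi-Lipschitz change of variables. The remaining pairs that contribute are at distance at least $\rho/8$.
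\end{enumerate}

\begin{lemma}\label{nonlin}
Let $F_0$ be a $C^1$ local diffeomorphism defined near a compact set $Y\subset\R^2$, and let $Y'$ be a compact subset of the interior of $Y$. Suppose that for all $y$ and $\xi\ne0$,
\[
\sum_{x\in Y,\ F_0(x)=y}\vartheta(DF_0(x),\xi)\le\Theta .
\]
If $F$ is $C^{1+\gamma}$ and sufficiently $C^1$-close to $F_0$ on $Y$, then for $v$ supported in $Y'$,
\[
[F_*v]^2\le K_0\Theta[v]^2+K\|v\|_{L^2}^2 .
\]
The constant $K$ depends only on $F_0,Y,Y',\Theta$ and the $C^{1+\gamma}$ norm of $F$.
\end{lemma}

\begin{proof}
Choose $\rho$ so that the $4\rho$-neighborhood of $Y'$ lies in $Y$, and so that
\[
\|DF_0(x)^{-1}DF_0(x')-I\|\le\tfrac14\quad\text{for }x,x'\in Y,\ |x-x'|\le3\rho .
\]
Choose $\rho'$ so that if $x'\in Y'$ and $|F_0(x')-y|\le2\rho'$, then $y$ has an $F_0$-preimage within $\rho/2$ of $x'$. Take $F$ so close to $F_0$ that $|F-F_0|\le\rho'$, and that the displayed bound holds with $DF(x')$ in place of $DF_0(x')$ and $1/2$ in place of $1/4$.

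Let $\{\theta_y\}$ be a smooth partition of unity, indexed by the lattice $\rho'\mathbb Z^2$, with $\theta_y$ supported in $B(y,\rho')$. Its multiplicity is at most $4$. For each $y$, let $P(y)$ be the set of $F_0$-preimages of $y$ within $\rho/2$ of $Y'$. The discs $B(x,\rho)$, $x\in P(y)$, are disjoint, because $F_0$ is injective on $B(x,3\rho)$. Let $0\le\beta_x\le1$ be a bump function equal to $1$ on $B(x,\rho/2)$ and supported in $B(x,3\rho/4)$. Put
\[
v_{y,x}=\beta_x\cdot(\theta_y\circ F)\cdot v .
\]
Then $\theta_y\,F_*v=\sum_{x\in P(y)}F_*v_{y,x}$.

On $B(x,\rho)$ write $F=y+DF_0(x)h_{y,x}$, so that $\|Dh_{y,x}-I\|\le1/2$. Lemma~\ref{affine} gives
\[
[\theta_y\,F_*v]^2\le\Theta\sum_{x\in P(y)}\big[(h_{y,x})_*v_{y,x}\big]^2 .
\]
Only finitely many pairs $(y,x)$ occur. Sum over $y$ using (i), then apply (iii), and finally apply (ii) to the functions $\beta_x\cdot(\theta_y\circ F)$, whose sum is at most $1$.
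\end{proof}

We apply Lemma~\ref{nonlin} to each term of \eqref{P}. Take $F_0=\pi_i\circ f^T$, $Y=Y_i$ and
\[
Y'=\{x\in D:\ f^T(x)\in\overline B(z_i,3r/2)\}.
\]
For small $\mu$, the function $w_iu$ is supported in $Y'$. By Proposition~\ref{fol}, $F_i$ is $C^1$-close to $F_0$ and bounded in $C^{1+\gamma}$. Using (ii) for $w_i$, we get
\[
[\cP_tu]\le k\,(2K_0\Theta_T)^{1/2}[u]+K(T)\|u\|_{L^2}.
\]
The numbers $k$ and $K_0$ do not depend on $T$. By Proposition~\ref{key} there are arbitrarily large $T$ for which the coefficient of $[u]$ is at most $1/4$. Splitting the Fourier integral into low and high frequencies gives
\[
\|u\|_{L^2}\le\varepsilon[u]+K(\varepsilon)\|u\|_1\quad\text{for every }\varepsilon>0 .
\]
Taking $\varepsilon=1/(4K(T))$ and adding $\|\cP_tu\|_1\le\|u\|_1$ completes the proof.\qed

\end{document}
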